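\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\cond}{\mathfrak N}

\begin{document}

\title{The conductor of generic abelian varieties}
\author{Claude}
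\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Standard conjectures on $L$-functions imply that an abelian variety of
dimension $g$ over $\Q$ has conductor greater than $10^g$.  The examples
known to have conductor at most exponential in $g$ are built from products,
twists, or towers of curves, and so come with many endomorphisms.  We show
that this is unnecessary: there is a constant $C$ such that for infinitely
many $g$ there is a principally polarized abelian variety over $\Q$ of
dimension $g$ and conductor at most $C^g$, with geometric endomorphism ring
$\Z$ and with $2$-adic Galois image open in $\GSp_{2g}(\Z_2)$.  The examples
are Pryms of double covers of the curves in a Golod--Shafarevich tower, all
specialized at the same value of a moving branch point.  They have
Mordell--Weil rank bounded below by a constant times the logarithm of the
conductor, and they fill a number of isogeny classes that is superpolynomial
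in $g$.
\end{abstract}

\tableofcontents

\section{Introduction}

How small can the conductor $\cond_A$ of an abelian variety $A/\Q$ of large
dimension $g$ be?  Fontaine \cite{Fontaine} and Abrashkin \cite{Abrashkin}
showed that it is never $1$, and Mestre \cite{Mestre} deduced from the
expected analytic properties of $L(A,s)$ that $\cond_A>10^g$.  The powers of
an elliptic curve show that this has the right shape, so the question is
only interesting for varieties that do not decompose.  Here the familiar
examples, such as the Jacobians of the modular curves $X_0(p)$, have
$\log\cond_A$ of order $g\log g$.  Brumer and Kramer \cite{BK}, in a
discussion of simple semistable abelian varieties, asked whether
$\log\cond_A\gg g\log g$ always holds.  Venkatesh asked whether one can have
$\log\cond_A=O(g)$ for Jacobians.

The latter question was recently answered by Keller and Pagano \cite{KP}.
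They, and independently Chenal \cite{Chenal}, used the Golod--Shafarevich
inequality to construct an infinite tower of \'etale Galois covers of a
curve over $\Q$ in which a rational point splits completely, and Keller and
Pagano showed that the Jacobians in their tower have $\log\cond=O(g)$.  These
Jacobians are of course highly decomposable, since each contains the previous
one and is acted on by a group of order proportional to $g$.  The construction
says nothing about the dimensions or endomorphisms of their geometrically
simple factors.  The same objection applies to the twists of an elliptic curve
by the Artin representations of a class field tower, which may be simple over
$\Q$ but split completely over $\bar\Q$.  One is thus led to ask whether
exponential growth is possible for {\em geometrically simple} varieties,
or even for ``generic'' ones, meaning those with Mumford--Tate group
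$\GSp_{2g}$.

We show that it is.  There is a constant $C$ such that, for infinitely many
$g$, there is a principally polarized $A/\Q$ of dimension $g$ with open
$2$-adic Galois image in $\GSp_{2g}(\Z_2)$, and satisfying
\[
\End(A_{\bar\Q})=\Z,\qquad \cond_A\le C^g,\qquad \rank A(\Q)\ge g/2^{80}.
\]
Moreover, for some $\delta>0$ these varieties can be found in at least
$\exp\exp((\log g)^\delta)$ distinct geometric isogeny classes.  (See Theorem
\ref{thm:main}.)  The result is unconditional.  It shows that genericity does
not improve the order of magnitude in Mestre's bound, and also that generic
varieties can have rank $\gg\log\cond_A$.  We do not claim that the examples
are semistable at odd primes.  Thus the inequality proposed by Brumer and
Kramer fails for geometrically simple varieties, but we do not settle their
question in the semistable case.

The idea is to replace the Jacobian of a curve $Y$ in the tower by the Prym of
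a double cover
\[
w^2=h\cdot(1-x/t)
\]
of $Y$.  Here $x:Y\to\P^1$ is the map to the bottom of the tower, $\sqrt h$
defines another curve in the tower, and $t$ is a parameter.  The factor $h$ is
there to destroy the automorphisms of $Y$, and the factor $1-x/t$ produces a
family to which monodromy arguments apply.  Moving one branch point and then
recognizing the group from its local monodromies is an established way to
prove that a monodromy group is large; see \cite{Hall} for quadratic twists
and \cite{Rains} for cyclic Pryms.  In our case an entire fiber of $x$ moves,
so the local monodromies have large rank, and we use Hodge theory in place of
the classification of reflection groups.

There are three things to check.  The first is that a suitable $h$ exists.  We
need a quadratic character of an open subgroup of the Galois group of the
tower that induces irreducibly.  It is important that the character be
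quadratic, as a character of higher order would give the Prym extra
endomorphisms.  We find many such characters by playing the growth of the
number of generators of open subgroups against the small size of $H^2$ of a
finite $2$-group.

The second is that the family has full symplectic monodromy.  Up to a quadratic
twist, its cohomology is the middle convolution of the induced representation,
so is irreducible by Katz's theory \cite{Katz}.  The only other groups allowed
by the classification of Mumford--Tate groups contain no unipotent element
of small enough rank.

The third is that one can specialize.  Applying Hilbert irreducibility to each
family separately would give a value of $t$ depending on $Y$, with no control
on the new bad primes.  However, all of the $2$-adic monodromy groups are
pro-$2$ groups whose quadratic characters come from a single short list.
Serre's Frattini argument \cite[\S10.6]{SerreMW} therefore produces one
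rational number $t_0$ that works for every $Y$ and $h$ at once.

The paper is arranged as follows.  Section 2 constructs the tower.  This is a
variant of the construction of \cite{Chenal,KP}, included because we need
control at $2$ of the additional double cover.  Section 3 produces the
characters, Section 4 computes the monodromy of the Pryms and shows that their
obvious sections are independent, and Section 5 chooses $t_0$.  Section 6
assembles the main theorem and notes what is left open.

\section{A tower with a split fiber}

We write $G_k$ for the absolute Galois group of a field $k$, and fix embeddings
of $\bar\Q$ in $\bar\Q_2$ and $\C$.  For a pro-$2$ group $H$, we write $d(H)$
for its minimal number of generators.  Subgroups and generation are always
meant in the topological sense.

\subsection{The Galois action}

Let $k$ have characteristic $0$, and let $\Sigma\subset\P^1(k)\setminus\{0\}$ be
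finite.  Let $\pi_\Sigma$ be the maximal pro-$2$ quotient of
$\pi_1(\P^1_{\bar k}\setminus\Sigma,0)$.  Since the base point is rational,
$G_k$ acts on $\pi_\Sigma$.

\begin{lem}\label{lem:action}
  The group $G_k$ acts trivially on the Frattini quotient of $\pi_\Sigma$, and
  its image in $\Aut(\pi_\Sigma)$ is a pro-$2$ group.  If $k=\Q$, and $\ell$ is
  an odd prime modulo which the points of $\Sigma\cup\{0\}$ are distinct, then
  the action is unramified at $\ell$.
\end{lem}

\begin{proof}
  The Frattini quotient is generated by the images of the inertia groups.  Each
  of these has order at most $2$, and is $G_k$-stable because the corresponding
  point is rational.  This proves the first claim.  The second follows, since
  the automorphisms of a finitely generated pro-$2$ group that are trivial on
  the Frattini quotient form a pro-$2$ group.  The last claim is Grothendieck's
  specialization theorem for the prime-to-$\ell$ fundamental group
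  \cite[Exp.~XIII]{SGA1}.
\end{proof}

For the rest of the paper, we put
\[
c=2^{80},\qquad r=c-1,\qquad
B=\{1,\dots,r\}\cup\{1+4c,\dots,r+4c\},
\]
and let $\pi=\pi_B$, a free pro-$2$ group of rank $2r-1$.  Let $S_0$ be the set
of primes less than $5c$.  The points of $B\cup\{0,\infty\}$ are distinct modulo
every prime outside $S_0$.

Suppose that $\pi\to\Gamma$ is a $G_k$-invariant surjection.  It extends to a
homomorphism on $\pi_1(\P^1_k\setminus B,0)$ that is trivial on the copy of $G_k$
given by the base point.  Each open subgroup $H\subset\Gamma$ thus determines
a smooth projective geometrically connected curve $Y_H/k$ and a map
$x:Y_H\to\P^1$ of degree $[\Gamma:H]$.  This map is unramified outside $B$, and
its fiber over $0$ consists of $k$-rational points.

\subsection{Covers over $\Q_2$}

Let $F$ be the pro-$2$ completion of the free product of $r$ groups of order $2$.

\begin{prop}\label{prop:two}
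  There is a $G_{\Q_2}$-invariant surjection $\psi:\pi\to F$ under which every
  inertia group has image of order at most $2$, and which has the following
  property.  For any open subgroup $H\subset F$ and any $t\in\Q_2$ of valuation
  $-3$, the double cover of $Y_H$ obtained by adjoining $\sqrt{1-x/t}$ has
  semistable Jacobian over $\Q_2$.
\end{prop}

\begin{proof}
  Let $\mathcal X/\Z_2$ be the regular semistable model of $\P^1$ whose special
  fiber has one component for each of the distinct discs
  \[
  |x-i|\le 2^{-j}\quad(1\le i\le r,\ 0\le j\le 80),\qquad |x|\le 2.
  \]
  It is obtained from $\P^1_{\Z_2}$ by repeatedly blowing up smooth
  $\F_2$-points of the special fiber, and its dual graph is a tree.  For
  $1\le i\le r$, let $E_i$ be the component corresponding to $|x-i|\le|c|$, and
  let $E_0$ be the one corresponding to $|x|\le2$.  These are distinct leaves of
  the tree.  Put
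  \[
  v_i=-\frac{c}{x-i}\quad(1\le i\le r),\qquad v_0=-\frac{x}{4t},
  \]
  so that
  \[
  1+4v_i=\frac{x-i-4c}{x-i}\quad(1\le i\le r),\qquad 1+4v_0=1-\frac xt.
  \]
  Each $v_i$ defines a morphism $\mathcal X\to\P^1_{\Z_2}$.  It contracts all
  components other than $E_i$ to the point $0$ of the special fiber, and is an
  isomorphism away from that point.

  The morphism $q:\P^1_{\Z_2}\to\P^1_{\Z_2}$ given by $y\mapsto y^2+y$ is finite
  of degree $2$, with involution $y\mapsto-1-y$.  Its generic fiber is obtained
  by adjoining $\sqrt{1+4v}$, and it is \'etale over every point of the special
  fiber other than $\infty$.  Let $Z$ be the fiber product over $\mathcal X$ of
  the pullbacks of $q$ by $v_1,\dots,v_r$, and let $Z'\to Z$ be the further
  pullback of $q$ by $v_0$.  At a closed point of $\mathcal X$, at most one
  $v_i$ takes the value $\infty$, and if one does, it is a local isomorphism
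  there.  Thus $Z$ and $Z'$ are locally \'etale either over $\mathcal X$ or over
  the $y$-line, and both are semistable curves over $\Z_2$.

  The special fiber of $Z$ is a union of copies of $\P^1_{\F_2}$ meeting at
  rational points.  There are $2^{r-1}$ of them over each of $E_1,\dots,E_r$ and
  $2^r$ over every other component, and there are $2^r$ nodes over each node.
  The group $W=(\Z/2)^r$ acts on the dual graph $\mathcal G$ freely on edges,
  and the quotient is the tree of $\mathcal X$.  The stabilizer of a vertex over
  $E_i$, $i\ge1$, is the $i$-th factor of $W$, and the other vertex stabilizers
  are trivial.  As the stabilizers generate $W$, the graph $\mathcal G$ is
  connected.  Let $\Delta$ be the group of all lifts of elements of $W$ to the
  universal cover $\tilde{\mathcal G}$.  By Bass--Serre theory
  \cite[Ch.~I]{SerreTrees}, $\Delta$ is a free product of $r$ groups of order $2$.

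  Let $\Delta'\subset\ker(\Delta\to W)$ be normal of $2$-power index in $\Delta$.
  The covering $\tilde{\mathcal G}/\Delta'\to\mathcal G$ prescribes a way to glue
  copies of the components of $Z_{\F_2}$ into a geometrically connected finite
  \'etale cover, with an action of $\Delta/\Delta'$ lifting that of $W$.  Since
  $Z$ is proper over $\Z_2$, this cover lifts uniquely, together with the action,
  to a finite \'etale cover $\mathcal Y\to Z$ \cite[Exp.~X, 2.1]{SGA1}.  The
  generic fiber of $\mathcal Y$ is a geometrically connected
  $\Delta/\Delta'$-cover of $\P^1_{\Q_2}$, branched only over $B$ and with
  ramification index $2$.  The section $x=0$ of $\mathcal X$ specializes to a
  point where $v_1,\dots,v_r$ vanish.  Over that point $\mathcal Y$ is \'etale,
  with all preimages rational, so the fiber over $x=0$ is split by Hensel's lemma.

  Passing to the limit over $\Delta'$, we obtain a homomorphism
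  $\pi_1(\P^1_{\Q_2}\setminus B,0)\to F$ which is trivial on $G_{\Q_2}$ and
  surjective on the geometric fundamental group.  This gives $\psi$.  Finally,
  any of the double covers in the statement is dominated by the generic fiber of
  some $\mathcal Y\times_ZZ'$.  The latter is \'etale over $Z'$, hence semistable,
  and an isogeny factor of a semistable Jacobian is semistable.
\end{proof}

\subsection{Descent to $\Q$}

We now take Galois coinvariants, as in \cite[\S\S2--3]{Chenal}.

\begin{prop}\label{prop:tower}
  There is a quotient $\Gamma$ of $F$ such that the composition
  $\theta:\pi\to F\to\Gamma$ is $G_\Q$-invariant, and such that $\Gamma$ has a
  pro-$2$ presentation with $r$ generators and $m<r^2/4$ relations, all lying in
  the Frattini subgroup of the free group.
\end{prop}

\begin{proof}
  By Lemma \ref{lem:action}, the image of $G_\Q$ in $\Aut(\pi)$ is the Galois
  group of a pro-$2$ extension of $\Q$ in which no finite prime outside $S_0$
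  ramifies.  Its quadratic subfields lie in the field generated by $\sqrt{-1}$
  and the $\sqrt\ell$ for $\ell\in S_0$.  It is therefore generated by $|S_0|+1$
  elements $\sigma_j$.  Let $z_1,\dots,z_{2r-1}$ generate $\pi$, and let $\Gamma$
  be the quotient of $F$ by the relations $\psi(\sigma_j(z_i)z_i^{-1})$.  These
  lie in the Frattini subgroup, again by Lemma \ref{lem:action}.  The
  automorphisms $\sigma$ with $\theta\circ\sigma=\theta$ form a closed subgroup
  containing every $\sigma_j$, so $\theta$ is invariant.

  There are fewer than $1.26X/\log X$ primes up to $X$ \cite{RS}, and thus
  $|S_0|<0.115c$.  Including the $r$ relations of $F$, we have
  \[
  m=r+(2r-1)(|S_0|+1)<3r+0.23\,rc<r^2/4.\qedhere
  \]
\end{proof}

We fix this $\Gamma$ from now on.  Each of its open subgroups $H$ gives a curve
$Y_H/\Q$, whose base change to $\Q_2$ is one of the curves of Proposition
\ref{prop:two}.

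\section{Characters with trivial stabilizer}

For $H\subset\Gamma$ open and normal, call a character $\chi:H\to\{\pm1\}$
{\em free} if its stabilizer in $\Gamma/H$ is trivial.  By Mackey's criterion,
$\Ind_H^\Gamma\chi$ is then absolutely irreducible, and two free characters of
$H$ induce isomorphic representations only if they are conjugate.

To find free characters, we first need subgroups with many generators.  The next
two lemmas are a special case of the argument used by Jaikin-Zapirain
\cite[Appendix]{EJ} to bound subgroup growth; we give the short proofs.  For a
quotient $G$ of $\Gamma$, let $I$ be the augmentation ideal of $R=\F_2[[G]]$, and
put
\[
P_G(\tau)=\sum_{j\ge0}\dim(I^j/I^{j+1})\,\tau^j.
\]

\begin{lem}\label{lem:GS}
  Let $H\subset\Gamma$ be an open normal subgroup or the trivial subgroup, and let
  $G=\Gamma/H$.  If $0<\tau<1$ and $P_G(\tau)$ converges, then
  \[
  (r\tau-m\tau^2-1)P_G(\tau)\le d(H)-1.
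  \]
\end{lem}

\begin{proof}
  The presentation of $\Gamma$ gives the beginning of a free resolution of $\F_2$,
  and hence a complex $R^m\to R^r\to R$ with middle homology $H_1(H,\F_2)$.  Both
  matrices have entries in $I$, and the second map takes $(I^{j-1})^r$ onto $I^j$
  for $j\ge1$.  It follows that the middle homology of
  \[
  (R/I^{j-2})^m\to(R/I^{j-1})^r\to R/I^j
  \]
  is a quotient of $H_1(H,\F_2)$, where $I^j=R$ for $j\le0$.  With
  $q_j=\dim R/I^j$, the second map has rank $q_j-1$, and so
  \[
  rq_{j-1}\le mq_{j-2}+q_j-1+d(H)\qquad(j\ge1).
  \]
  Now multiply by $(1-\tau)\tau^{j-1}$ and sum, using
  $\sum_{j\ge1}(1-\tau)\tau^{j-1}q_j=P_G(\tau)$.
\end{proof}

\begin{lem}\label{lem:growth}
  There is a constant $\beta>0$ such that $\Gamma$ has open normal subgroups $H$
  of arbitrarily large index $2^s$ with $d(H)\ge\exp(s^\beta)+2s^3$.
\end{lem}

\begin{proof}
  Let $\tau=2/r$, so that $\kappa=r\tau-m\tau^2-1$ is positive.  Choose
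  $0<\tau_0<\tau_1<\tau$ with $r\tau_0-m\tau_0^2-1>0$.  Lemma \ref{lem:GS} for
  $H=1$ shows that $P_\Gamma(\tau_0)$ diverges.

  Let $\Gamma_n$ be the Zassenhaus filtration, and let
  $c_n=\dim\Gamma_n/\Gamma_{n+1}\le r^n$.  Jennings' theorem
  \cite[Ch.~11, 12]{DDMS} states that
  \[
  P_{\Gamma/\Gamma_{n+1}}(X)=\prod_{i\le n}(1+X^i)^{c_i},\qquad
  P_\Gamma(X)=\prod_{i\ge1}(1+X^i)^{c_i}.
  \]
  Thus $\sum_nc_n\tau_0^n$ diverges, and $c_n\ge\tau_1^{-n}$ for infinitely many
  $n$.  For such an $n$, the subgroup $H=\Gamma_{n+1}$ has index $2^s$ with
  $c_n\le s\le r^{n+1}$, and Lemma \ref{lem:GS} gives
  \[
  d(H)\ge\kappa(1+\tau^n)^{c_n}\ge\kappa\exp\bigl(\tfrac12(\tau/\tau_1)^n\bigr).
  \]
  Any $\beta>0$ with $r^\beta<\tau/\tau_1$ will do.
\end{proof}

\begin{prop}\label{prop:free}
  There are open normal subgroups $H\subset\Gamma$ of arbitrarily large index
  $2^s$ having at least $2^{\exp(s^\beta)-1}$ free characters.
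\end{prop}

\begin{proof}
  Let $H$ be any open normal subgroup, of index $2^s$, and let $V=H^1(H,\F_2)$.
  Say that $H$ is {\em good} if the fixed space of every nonidentity element of
  $\Gamma/H$ has codimension greater than $s$ in $V$.  In that case these fixed
  spaces cover at most half of $V$, so there are at least $2^{d(H)-1}$ free
  characters.

  If $H$ is not good, choose a nonidentity element whose fixed space has
  codimension at most $s$, and let $Q$ be its normal closure in $\Gamma/H$.  The
  group $Q$ is generated by at most $s$ conjugates of that element, so $V^Q$ has
  codimension at most $s^2$.  A power-commutator presentation of $Q$ has at most
  $s(s+1)/2$ relations, so $\dim H^2(Q,\F_2)\le s^2$.  Let $H_1$ be the preimage
  of $Q$ in $\Gamma$.  This is a normal subgroup of smaller index, and the exact
  sequence
  \[
  H^1(H_1,\F_2)\to V^Q\to H^2(Q,\F_2)
  \]
  shows that $d(H_1)\ge d(H)-2s^2$.

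  Start with a subgroup $H$ from Lemma \ref{lem:growth} and repeat this step.
  After at most $s$ steps we reach a good subgroup $H'$, of index $2^{s'}\le2^s$,
  with $d(H')\ge\exp(s^\beta)\ge\exp(s'^\beta)$.  Since $d(H')\le r2^{s'}$, we
  have $s'\to\infty$ as $s\to\infty$.
\end{proof}

\section{Monodromy of the Pryms}

Let $H\subset\Gamma$ be open and normal of index $N>2$, and let $\chi$ be a free
character of $H$.  Put $Y=Y_H$, and let $h\in\Q(Y)$ be such that $Y_{\ker\chi}$ is
obtained by adjoining $\sqrt h$.  Let
\[
T=\A^1_\Q\setminus(B\cup\{0\}),
\]
with coordinate $t$, and let $D\to Y\times T$ be the normalized double cover
obtained by adjoining a square root of $h\cdot(1-x/t)$.  Its branch locus is the
disjoint union of the divisors $x=t$ and $x=\infty$ and a constant divisor lying
over $B$.  Each of these is \'etale over $T$, so $D\to T$ is a smooth projective
family of geometrically connected curves.  Writing $\iota$ for the involution of
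$D$, we define the Prym
\[
A=A_\chi=(1-\iota)\Pic^0(D/T).
\]
This is an abelian scheme over $T$, say of relative dimension $g$.

\subsection{The Prym as a convolution}

We view $L=\Ind_H^\Gamma\chi$ as a local system of $\Q$-vector spaces on
$\P^1(\C)\setminus B$.  It is absolutely irreducible of rank $N$.  Its local
monodromy $\gamma_b$ at $b\in B$ satisfies $\gamma_b^2=1$, and we put
$e_b=\rank(\gamma_b-1)$.  Let $\varepsilon_t$ be the rank one local system with
monodromy $-1$ at $t$ and $\infty$.  The anti-invariant part of the direct image of
the constant sheaf on $D_t$ is generically $L\otimes\varepsilon_t$, and thus
\begin{equation}\label{eq:H1}
H^1(A_t,\Q)\cong H^1(\P^1,j_*(L\otimes\varepsilon_t)),
\end{equation}
where $j$ is the inclusion of the open set on which the local system is defined.

\begin{lem}\label{lem:dim}
  We have $2g=\sum_be_b$ and $N\le g\le rN$.  Moreover, $0<e_b\le2g/5$ for some
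  $b\in B$.
\end{lem}

\begin{proof}
  The local system $L\otimes\varepsilon_t$ has no invariants at $t$ or $\infty$.
  So the sheaf in \eqref{eq:H1} has Euler characteristic $2N-(2N+\sum_be_b)$, and
  has no $H^0$ or $H^2$.  This gives the formula for $g$.  In the same way,
  $H^1(\P^1,j_*L)$ has dimension $\sum_be_b-2N$, so $g\ge N$, while $g\le rN$
  because $e_b\le N$.

  A group generated by at most four involutions with product $1$ has an abelian
  subgroup of index at most $2$.  Since $L$ is irreducible and $N>2$, at least
  five of the $e_b$ must be nonzero, and the last claim follows.
\end{proof}

As $t$ varies, the cohomology of the twist of $L$ by $\sqrt{t-x}$ forms a local
system $M=\MC_{-1}(L)$ on $\A^1(\C)\setminus B$, the middle convolution of $L$.
Since $1-x/t=(t-x)/t$, the local system on $T(\C)$ formed by the spaces
\eqref{eq:H1} is the twist of $M$ by the quadratic character of $\sqrt t$.  In
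particular, $M$ is symplectic.  We use the following results of Katz
\cite[Ch.~2, 5, 6]{Katz}; see \cite{DR1,DR2} for a treatment in terms of monodromy
matrices.

\begin{thm}[Katz]\label{thm:katz}
  Let $L$ be an irreducible complex local system of rank at least $2$ on
  $\A^1(\C)\setminus B$, and let $M=\MC_{-1}(L)$.  Then $M$ is irreducible, and
  $\MC_{-1}(M)\cong L$.  If $\gamma_b$ and $\gamma'_b$ are the local monodromies of
  $L$ and $M$ at $b\in B$, then the action of $\gamma'_b$ on
  $M/\ker(\gamma'_b-1)$ is conjugate to that of $-\gamma_b$ on
  $L/\ker(\gamma_b-1)$.
\end{thm}

In our case $\gamma_b$ acts as $-1$ on $L/\ker(\gamma_b-1)$, and hence
\begin{equation}\label{eq:unip}
(\gamma_b'-1)^2=0,\qquad \rank(\gamma'_b-1)=e_b.
\end{equation}

\begin{prop}\label{prop:sp}
  The monodromy group of $A$ over $T(\C)$ is Zariski dense in $\Sp_{2g}$.
\end{prop}

\begin{proof}
  Let $G$ be the Zariski closure of the monodromy group of $M$, acting on a stalk
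  $V$.  It is generated by the unipotent elements $\gamma_b'$, so is connected, and
  it acts absolutely irreducibly.  It is thus semisimple, and is also the identity
  component of the algebraic monodromy group of $A$.  We must show that
  $G=\Sp(V)$.

  Take the stalk at a Hodge generic point.  Then $G$ is normal in the
  Mumford--Tate group \cite[Thm.~1]{Andre}.  As the centralizer of $G$ consists of
  scalars, the Mumford--Tate group is $\mathbb G_m\cdot G$.  Over $\C$, we may
  write $V$ as a tensor product of nontrivial irreducible representations of the
  simple factors of $G$.  The Hodge cocharacter has only two weights on $V$, so its
  image in the adjoint group is nontrivial on exactly one factor.  It lies in no
  proper $\Q$-subgroup of the Mumford--Tate group, and therefore $G_\Q$ permutes
  the factors transitively.

  Choose $b$ as in Lemma \ref{lem:dim}, and let $n=\gamma'_b-1=\log\gamma_b'$, a
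  nonzero $\Q$-rational element of $\Lie G$.  If $n$ had nonzero components in two
  simple factors, it would have a Jordan block of size at least $3$ on the tensor
  product, contrary to \eqref{eq:unip}.  So $n$ lies in a single factor, which must
  be $G_\Q$-stable.  It follows that $G$ is simple over $\C$.

  The irreducible representations of simple groups that can occur in a
  polarizable Hodge structure of type $\{(1,0),(0,1)\}$ are the minuscule
  representations of the classical groups \cite[\S1.3]{Deligne},
  \cite{SerreHT}.  Since $V$ is symplectic, it is the standard representation of
  a symplectic group, the representation $\wedge^k$ of $\SL_{2k}$, or a spin or
  half-spin representation.  The closure of every nonzero nilpotent orbit contains
  a long root element $e_\alpha$, so $\rank n\ge\rank e_\alpha$.  In a minuscule
  representation, $\rank e_\alpha$ is the number of weights $\mu$ with
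  $\langle\mu,\alpha^\vee\rangle=-1$.  The proportion of such weights is
  \[
  \binom{2k-2}{k-1}\Big/\binom{2k}{k}=\frac{k}{2(2k-1)}>\frac14
  \]
  for $\wedge^k$, and is $1/4$ for a spin or half-spin representation.  But
  $\rank n\le\frac15\dim V$, so only the first case is possible.
\end{proof}

\subsection{Sections}

The fiber of $Y_{\ker\chi}$ over $x=0$ is split, and $1-x/t$ is equal to $1$
there.  So the fiber of $D$ over $x=0$ consists of $2N$ sections
$P_1,\iota P_1,\dots,P_N,\iota P_N$ defined over $\Q$.  We obtain sections
\[
s_i=[P_i-\iota P_i]\in A(T),\qquad 1\le i\le N.
\]

\begin{prop}\label{prop:indep}
  The sections $s_1,\dots,s_N$ are linearly independent over $\Z$.
\end{prop}

\begin{proof}
  We work over $\C$.  Suppose that $\sum_im_is_i=0$ is a nontrivial relation, and
  let $\phi$ be a function whose divisor on the generic fiber of $D$ is
  $E=\sum_im_i(P_i-\iota P_i)$.  The fibers of $D$ are irreducible and
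  $\iota$-stable, so $u=\phi/\iota^*\phi$ has divisor $2E$ on the surface $D$.  In
  particular, $u$ is a unit on the preimage in $D$ of
  \[
  X=\{(x,t)\in T\times T:x\ne t\}.
  \]
  The form $du/u$ is anti-invariant and has a nonzero residue.  It therefore gives
  a nonzero class in $H^1(X,L\otimes\varepsilon)$, where $L$ is pulled back from
  the $x$-line and $\varepsilon$ is the rank one complex local system of
  $\sqrt{1-x/t}$.

  We show that this group vanishes by using the other projection, namely the
  locally trivial fibration $p:X\to T$ given by $x$.  On each fiber, $\varepsilon$
  has monodromy $-1$ at $t=0$ and $t=x$, and is unramified at the points of $B$.
  Thus $p_*\varepsilon=0$.  The stalk of $R^1p_*\varepsilon$ is an extension of
  $\bigoplus_{b\in B}\varepsilon|_{t=b}$ by the one-dimensional space
  $H^1(\A^1\setminus\{0,x\},\varepsilon)$, compatibly with variation of $x$.  So
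  $R^1p_*\varepsilon$ has a filtration with quotients of rank one.  As $L$ is
  irreducible of rank greater than one, we find
  \[
  H^1(X,L\otimes\varepsilon)=H^0(T,L\otimes R^1p_*\varepsilon)=0.\qedhere
  \]
\end{proof}

\section{Specialization}

Choose distinct primes $\ell_b\notin S_0$, one for each $b\in B\cup\{0\}$.  By the
Chinese remainder theorem, there is an odd integer $u_0$ such that $t_0=u_0/8$
satisfies
\begin{equation}\label{eq:t0}
v_{\ell_b}(t_0-b)=1\qquad\text{for all }b\in B\cup\{0\}.
\end{equation}
Let $S$ be the union of $S_0$ and the set of primes dividing
$\prod_{b\in B\cup\{0\}}(u_0-8b)$.  Note that $t_0$ and $S$ are chosen once and for
all, and do not depend on $H$ or $\chi$.

Now let $A$ be any finite product of the Pryms $A_\chi$, and let
$\Lambda\subset A(T)$ be the group generated by their sections $s_i$.  Let $\Pi$ be
the Galois group over $\Q(t)$ of the field generated by all geometric points $P$ of
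the generic fiber of $A$ such that $2^kP\in\Lambda$ for some $k$.  Multiplication
by $2$ is \'etale, so $\Pi$ is a quotient of $\pi_1(T)$.  Any $t_1\in T(\Q)$ thus
induces a homomorphism $G_\Q\to\Pi$, well defined up to conjugacy.

\begin{lem}\label{lem:pro2}
  The group $\Pi$ is a pro-$2$ group.  If $t_1\in T(\Q)$, and $\ell$ is an odd
  prime modulo which the points of $B\cup\{0,t_1,\infty\}$ are distinct, then
  $A_{t_1}$ has good reduction at $\ell$, and the homomorphism $G_\Q\to\Pi$ induced
  by $t_1$ is unramified at $\ell$.
\end{lem}

\begin{proof}
  We may assume that $A=A_\chi$.  Let $t$ denote either the generic point or $t_1$,
  let $k$ be its residue field, and let $\Sigma=B\cup\{t,\infty\}$.  The cover
  $D_t\to\P^1_k$ is unramified outside $\Sigma$, its geometric Galois closure has
  $2$-power degree, and it has a $k$-rational point over $0$.  It thus corresponds
  to a $G_k$-stable open subgroup of $\pi_\Sigma$.  The $2$-adic Tate module of
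  $\Pic^0(D_t)$ is a $G_k$-equivariant quotient of this subgroup, and contains
  $T_2A_t$.

  By Lemma \ref{lem:action}, $G_k$ acts on $T_2A_t$ through a pro-$2$ group.  The
  kernel of the action of $\Pi$ on $T_2A$ embeds in $\Hom(\Lambda,T_2A)$, so $\Pi$
  is pro-$2$.  The same lemma shows that $T_2A_{t_1}$ is unramified at $\ell$, so
  $A_{t_1}$ has good reduction there by the N\'eron--Ogg--Shafarevich criterion.
  Finally, at an odd prime of good reduction, dividing rational points by powers of
  $2$ gives unramified extensions.
\end{proof}

\begin{prop}\label{prop:onto}
  The homomorphism $G_\Q\to\Pi$ induced by $t_0$ is surjective.
\end{prop}

\begin{proof}
  Otherwise, since $\Pi$ is pro-$2$, some nontrivial character $\Pi\to\{\pm1\}$ is
  trivial on the image.  Any quadratic character of $\pi_1(T)$ is the Kummer
  character of a function
  \[
  f(t)=a\prod_{b\in J}(t-b),\qquad a\in\Q^\times,\quad J\subset B\cup\{0\}.
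  \]
  In our case $f$ is not a square, but $f(t_0)$ is, and so $J$ is nonempty.  Let
  $b\in J$ and $\ell=\ell_b$.  Since $\ell>2r+1$, there is an integer $t_1$ that is
  not congruent modulo $\ell$ to any element of $B\cup\{0\}$.  By Lemma
  \ref{lem:pro2}, the field $\Q(\sqrt{f(t_1)})$ is unramified at $\ell$, and thus
  $v_\ell(a)$ is even.  The points of $B\cup\{0\}$ are distinct modulo $\ell$, so
  \eqref{eq:t0} now shows that $v_\ell(f(t_0))$ is odd, a contradiction.
\end{proof}

\section{Conductors and ranks}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
  There are a finite set of primes $S$ and a constant $\delta>0$ with the following
  property.  For infinitely many $g$, there are at least
  $\exp\exp((\log g)^\delta)$ principally polarized abelian varieties $A/\Q$ of
  dimension $g$, no two isogenous over $\bar\Q$, such that:
  \begin{itemize}
  \item[(i)] the image of $G_\Q$ on $T_2A$ is open in $\GSp_{2g}(\Z_2)$, and in
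    particular $\End(A_{\bar\Q})=\Z$;
  \item[(ii)] the conductor of $A$ divides $\prod_{\ell\in S}\ell^{2g}$;
  \item[(iii)] $\rank A(\Q)\ge g/2^{80}$.
  \end{itemize}
\end{thm}

\begin{proof}
  Take $S$ and $t_0$ as in Section 5, and let $H$ be a subgroup of large index
  $N=2^s$ from Proposition \ref{prop:free}.  For each free character $\chi$ of $H$,
  let $A_0$ be the fiber of $A_\chi$ at $t_0$.  We first verify (i)--(iii) for
  $A_0$.

  By Proposition \ref{prop:onto}, the image of $G_\Q$ on $T_2A_0$ contains the
  closure of the monodromy group of $A_\chi$ over $T(\C)$.  By Proposition
  \ref{prop:sp}, this closure is an infinite compact Zariski dense subgroup of
  $\Sp_{2g}(\Q_2)$.  Its Lie algebra is then a nonzero ideal of
  $\mathfrak{sp}_{2g}(\Q_2)$, so it is open.  The similitude factor is the
  cyclotomic character, and thus the Galois image is open in $\GSp_{2g}(\Q_2)$.
  Every geometric endomorphism commutes with an open subgroup of this image, so is
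  a scalar.  This proves (i).

  By Lemma \ref{lem:pro2}, $A_0$ has good reduction outside $S$.  At an odd prime
  $\ell\in S$, the wild inertia group is pro-$\ell$, while the image of $G_\Q$ on
  $T_2A_0$ is pro-$2$.  So the Swan conductor vanishes, and the conductor exponent
  is at most $2g$.  The curve $D_{t_0}$ is a quotient of the double cover of
  $Y_{\ker\chi}$ obtained by adjoining $\sqrt{1-x/t_0}$, and $v_2(t_0)=-3$.  By
  Proposition \ref{prop:two}, $A_0$ is semistable at $2$, so the exponent there is
  at most $g$.  This proves (ii).

  Suppose that a $\Z$-linear combination $\sigma$ of $s_1,\dots,s_N$ vanishes at
  $t_0$.  For each $k$, the finite $\Pi$-set $[2^k]^{-1}(\sigma)$ then has an
  element fixed by the image of $G_\Q$, namely the one specializing to $0$.  By
  Proposition \ref{prop:onto}, that element is fixed by $\Pi$.  Thus $\sigma$ is
  divisible by every power of $2$ in $A_\chi(\Q(t))$.  This group is finitely
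  generated by the Lang--N\'eron theorem, so $\sigma$ is torsion, and the
  combination is trivial by Proposition \ref{prop:indep}.  We conclude that
  $\rank A_0(\Q)\ge N\ge g/r$, which proves (iii).

  Next, the principal polarization of $\Pic^0(D_{t_0})$ restricts to a polarization
  of $A_0$ whose kernel is killed by $2$.  Since $G_\Q$ acts on this kernel through
  a $2$-group, it contains a rational point of order $2$ unless it is trivial.  Such
  a point generates an isotropic subgroup, so the polarization descends to a
  polarization of smaller degree on the quotient \cite[\S23]{Mumford}.  Repeating
  this, we find that $A_0$ is isogenous over $\Q$ to a principally polarized
  variety, and this also satisfies (i)--(iii).

  It remains to count.  Suppose that $\chi$ and $\chi'$ give varieties $A_0$ and
  $A_0'$ that are isogenous over $\bar\Q$.  By (i), the group of geometric
  homomorphisms between them has rank one, so $G_\Q$ acts on it by a character with
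  values in $\{\pm1\}$.  Applying Proposition \ref{prop:onto} to
  $A_\chi\times A_{\chi'}$, we see that $\Pi$ acts in the same way on the
  corresponding line in $\Hom(T_2A_0,T_2A_0')$.  The two middle convolutions
  therefore satisfy $M'\cong M\otimes\xi$ over $\Q_2$, for some character
  $\xi:\pi_1(T(\C))\to\{\pm1\}$.  Both $M$ and $M'$ have unipotent monodromy at every
  point of $B\cup\{0\}$, so $\xi$ is trivial.  Being semisimple with the same traces,
  $M$ and $M'$ are isomorphic over $\C$.  By Theorem \ref{thm:katz}, the induced
  representations are isomorphic, and thus $\chi$ and $\chi'$ are conjugate.

  There are at least $2^{\exp(s^\beta)-1}/N$ conjugacy classes of free characters,
  and the corresponding dimensions lie between $N$ and $rN$.  So some dimension $g$
  in this range accounts for at least $2^{\exp(s^\beta)-1}/(rN^2)$ geometric isogeny
  classes.  For large $s$, this exceeds $\exp\exp((\log g)^{\beta/2})$.
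\end{proof}

\begin{rem}
  The identity component of the $2$-adic algebraic monodromy group is contained in
  the Mumford--Tate group, by Deligne's theorem on absolute Hodge classes
  \cite{DMOS}.  So (i) also implies that $A$ has Mumford--Tate group $\GSp_{2g}$.
  With $C=\prod_{\ell\in S}\ell^2$, parts (ii) and (iii) give $\cond_A\le C^g$ and
  $\rank A(\Q)\ge(2^{80}\log C)^{-1}\log\cond_A$.
\end{rem}

\subsection{Loose ends}

The main gap is semistability.  Our set $B$ has few bad primes because it consists
of small integers, but for the same reason many of its points collide modulo each of
those primes.  When three or more branch points agree modulo $\ell$, inertia at
$\ell$ can act through a nontrivial finite group on the part of the cohomology that
they contribute.  This costs only a bounded factor in $\cond_A^{1/g}$, but it can
prevent the reduction from being semistable.  Removing it would require relations
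outside the Frattini subgroup of $F$, which the count in Proposition
\ref{prop:tower} does not allow.  The question of \cite{BK} for semistable
varieties thus needs another construction.

We also have little control over which dimensions occur, and we do not know whether
there is a generic abelian variety of conductor at most $C^g$ in {\em every}
dimension $g$.  Finally, the constant $C$ is enormous, and we have made no attempt
to reduce it.

\end{document}
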